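\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,esint,hyperref,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\var}{{\rm Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\st}{\mathfrak{t}}
\newcommand{\lp}{\lessapprox}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[A Stein--Str\"omberg theorem in BV]{A Stein--Str\"omberg theorem for the variation of \\ centered maximal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 26B30, 46E35, 52A21.}
\keywords{Maximal operators; bounded variation; convex bodies; high dimensions}

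\maketitle

\begin{abstract}
We prove that the centered maximal operator of any convex body $B(0,1)\subset K\subset B(0,\kappa)$ in $\R^d$ satisfies $\var(M_Kf)\le Cd\log(2d\kappa)\var(f)$, with $C$ absolute. This settles the case of nonsmooth bodies, left open by Long, and gives a polynomial upper bound in a problem of Carneiro and Weigt on the growth of the constant with the dimension.
\end{abstract}

\section{Introduction}

\subsection{Background}
Let $K\subset\R^d$ be a compact convex set with the origin in its interior. For $f\in L^1_{\rm loc}(\R^d)$ put
$$A_rf(x):=\fint_{x+rK}f,\qquad M_Kf(x):=\sup_{r>0}A_r|f|(x).$$
When $K$ is the Euclidean ball, $M_K$ is the centered Hardy--Littlewood maximal operator. Dilating $K$ does not change $M_K$, so we always assume that
\begin{equation}\label{round}
B(0,1)\subset K\subset B(0,\kappa).
\end{equation}

Two lines of research on this operator meet in the present paper. The first is its regularity, beginning with the theorems of Kinnunen \cite{Kin} and Luiro \cite{Lui} on boundedness and continuity in $W^{1,p}(\R^d)$ for $p>1$. The second is its behavior in high dimensions. Stein and Str\"omberg \cite{SS} showed that the weak type $(1,1)$ constant of $M_K$ is $O(d\log d)$ for every symmetric $K$, although the usual covering argument gives only an exponential bound. For Euclidean balls see also \cite{SpSt}.

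\subsection{Regularity at $p=1$}
Haj\l asz and Onninen \cite{HO} asked whether $\|\nabla Mf\|_1\le C\|\nabla f\|_1$. In the class $BV(\R^d)$ of integrable functions with $\var(f):=|Df|(\R^d)<\infty$, the inequality reads
\begin{equation}\label{endpoint}
\var(M_Kf)\le C\,\var(f).
\end{equation}
On the line it was proved by Kurka \cite{Ku}. The uncentered operator on the line is bounded \cite{Ta,AP} and continuous \cite{CMP,GRK} at this endpoint, and Weigt \cite{We} proved boundedness for uncentered cubes in all dimensions. More recently, \eqref{endpoint} was established for disks in the plane by OpenAI \cite{OA}. Long \cite{Lo} extended that proof to all dimensions, for bodies with $C^{1,\theta}$ boundary and for certain $C^1$ bodies.

\subsection{Arbitrary bodies and high dimensions}
The constants in \cite{Lo} depend on the regularity of $\partial K$, and the following is left open there, in particular for cubes.

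\begin{question}[\cite{Lo}]
Does \eqref{endpoint} hold for every convex body?
\end{question}

Carneiro and Weigt \cite{CW} began the study of the constant as $d\to\infty$. For Euclidean balls they showed that it is at least $c\sqrt d\log d$, and they proved a matching upper bound for radially decreasing functions and for radial characteristic functions.

\begin{question}[\cite{CW}]
How fast does the constant in \eqref{endpoint} grow with $d$?
\end{question}

We answer the first question and show that the bound of Stein and Str\"omberg holds for the second.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $d\ge1$, every convex body $K$ satisfying \eqref{round} and every $f\in BV(\R^d)$,
$$\var(M_Kf)\le C\,d\log(2d\kappa)\,\var(f).$$
If $f\in W^{1,1}(\R^d)$, then $M_Kf\in W^{1,1}_{\rm loc}(\R^d)$.
\end{theorem}

No symmetry or smoothness is assumed. One can take $\kappa\le\sqrt d$ for the $\ell^p$ balls and $\kappa\le d$ for any body in John's position, so in these cases the constant is $O(d\log d)$. Theorem \ref{main} follows from an estimate in which neither the dimension nor the body affects the constant.

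\begin{theorem}\label{free}
There is an absolute constant $C$ with the following property. Let $K$ satisfy \eqref{round}, let $r_1,\dots,r_n>0$ satisfy $r_{k+1}\ge(2d\kappa)^Cr_k$, and let $I_k\subset[r_k,(1+\frac1d)r_k]$ be compact intervals. Then every real $f\in BV(\R^d)$ satisfies
$$\var\Big(\sup_{r\in I_1\cup\dots\cup I_n}A_rf\Big)\le C\,\var(f).$$
\end{theorem}

In particular, for dyadic radii the constant is $O(\log(2d\kappa))$. We show in Section \ref{remarks} that the order $\log d$ is attained by Euclidean balls. Table \ref{table} summarizes the situation.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\centering
\caption{The inequality \eqref{endpoint} for $d\ge2$. In the last column $\kappa\le d$.}\label{table}
\begin{tabular}{|l|c|c|}
\hline
Averages & Validity & Size of the constant\\ \hline
Euclidean balls & YES \cite{OA,Lo} & $\gtrsim\sqrt d\log d$ \cite{CW}; \ $\lesssim d\log d$: Theorem \ref{main}\\ \hline
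$C^{1,\theta}$ bodies & YES \cite{Lo} & $\lesssim d\log d$: Theorem \ref{main}\\ \hline
Cubes, arbitrary bodies & YES: Theorem \ref{main} & $\lesssim d\log d$: Theorem \ref{main}\\ \hline
Arbitrary bodies, dyadic radii & YES: Theorem \ref{free} & $\lesssim\log d$, sharp for balls\\ \hline
\end{tabular}
\end{table}

Several ideas in the proof come from earlier work. Splitting the radii into polynomially separated families is in the spirit of \cite{SS} and of the localization theorem of Naor and Tao \cite{NT}. From \cite{OA}, as presented and extended in \cite{Lo}, we take the general plan: follow a direction of approximate monotonicity through the scales, refine the gradient to a positive measure, and charge errors at small scales with summable weights. The use of an anchor point on the boundary of the averaging set, and of a sweep by nested bodies through that point, also comes from there.

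There are two main new ingredients. The first is a local estimate, Proposition \ref{local}, which needs no regularity of $K$ and has only polynomial losses. It is proved by carrying a finite difference of the maximal function from small scales to large ones. The second is a random choice of directions, Lemma \ref{directions}, whose cost does not depend on $d$. No result of \cite{OA,Lo} is used.

\section{Proof of Theorem \ref{main}}

\subsection{Preliminaries}
Put $D:=2d\kappa$. We write $X\lesssim Y$ if $X\le CY$, and $X\lp Y$ if $X\le D^CY$, where $C$ is absolute.

Let $p$ be the gauge of $K$. By \eqref{round}, $|p(z)-p(z')|\le|z-z'|$. The polar body $K^\circ=\{q: q\cdot z\le p(z)\text{ for all }z\}$ lies in the closed unit ball. A subgradient $q$ of $p$ at $z$ belongs to $K^\circ$ and satisfies $q\cdot z=p(z)$. We write $q(z):=\nabla p(z)$ where this exists. Let $d\theta$ be the probability measure on $\partial K$ for which
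$$\int_{\R^d}g=d|K|\int_0^\infty\!\int_{\partial K} g(r\theta)\,d\theta\,r^{d-1}dr.$$
For smooth $f$ and $u(y,r):=A_rf(y)$, the divergence theorem gives
\begin{equation}\label{boundary}
\nabla u(y,r)=\frac dr\int f(y+r\theta)q(\theta)\,d\theta,\qquad \partial_ru(y,r)=\frac dr\Big(\int f(y+r\theta)\,d\theta-u(y,r)\Big).
\end{equation}

We use three ways of measuring how far a vector $v=|v|\hat v$ is from a unit direction $e$:
$$\Phi_e(v):=|v|-e\cdot v=\tfrac12|v||\hat v-e|^2,\qquad \Psi_e(v):=(|v|-3e\cdot v)_+,\qquad F_e(v):=|v|\big(|\hat v-e|-\tfrac12\big)_+^2.$$
Note that $F_e(v)\le3|v|$ and $|v|\le\Psi_e(v)+\Psi_{-e}(v)$.

\begin{lemma}\label{cones}
Let $e,e'$ be unit vectors and $\alpha:=(|e'-e|-\frac12)_+$. Then
\begin{enumerate}[label=(\roman*)]
\item $|v|-3e\cdot v\le-\frac12|v|+18F_e(v)$;
\item $F_e(v)\le2\alpha^2|v|+4\Phi_{e'}(v)$ and $\alpha^2|v|\le2F_e(v)+4\Phi_{e'}(v)$;
\item $\pi*F_e(V)\le2F_e(\pi*V)+9\big(\pi*|V|-|\pi*V|\big)$ for every probability measure $\pi$ and bounded vector field $V$.
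\end{enumerate}
\end{lemma}

\begin{proof}
If $|\hat v-e|\le1$, then $e\cdot\hat v\ge\frac12$, and otherwise $F_e(v)\ge\frac14|v|$. This gives (i). Part (ii) holds because $(|\hat v-e|-\frac12)_+$ is a $1$-Lipschitz function of $\hat v$. For (iii), fix a point and let $e'$ be the direction of $\pi*V$ there (take $e'=e$ if it vanishes). Then $\pi*\Phi_{e'}(V)=\pi*|V|-|\pi*V|$, and we apply (ii) with $\alpha^2\le\frac94$.
\end{proof}

The next lemma is our substitute for smoothness of $K$. Call $\theta\in\partial K$ \emph{$(\tau,\rho)$-flat} if the set $\{q\in K^\circ:q\cdot\theta\ge1-\tau\}$ has diameter at most $\rho$.

\begin{lemma}\label{flat}
Let $0<\tau\le d^{-2}$. The points that are not $(\tau,\rho)$-flat have $d\theta$-measure $\lesssim d^2\sqrt\tau/\rho$. If $\theta$ is $(\tau,\rho)$-flat, $q_0$ is a subgradient of $p$ at $\theta$ and $|w|\le\tau\ell/2$, then
\begin{equation}\label{linear}
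p(\ell\theta+w)\le\ell+q_0\cdot w+\rho|w|.
\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be a coordinate vector and $\Delta^s(z):=p(z+sv)+p(z-sv)-2p(z)\ge0$. If $q\in K^\circ$ and $q\cdot\theta\ge1-\tau$, then $\pm sq\cdot v\le p(\theta\pm sv)-1+\tau$. So $q\cdot v$ lies in an interval of length $(\Delta^s(\theta)+2\tau)/s$. By homogeneity and convexity, $\Delta^s(\theta)\le\Delta^{2s}(r\theta)$ for $1\le r\le2$. With $K':=(1+\frac1d)K$ and $s\le\frac1d$, we get
$$\int\Delta^s(\theta)\,d\theta\le\frac1{|K|}\int_{K'}\Delta^{2s}\le\frac{2s}{|K|}\,\big|K'\triangle(K'+2sv)\big|\lesssim ds^2.$$
Take $s=\sqrt\tau$, sum over the coordinates and use Markov's inequality.

For \eqref{linear}, let $q$ be a subgradient at $\ell\theta+w$. Then $q\cdot(\ell\theta+w)\ge\ell-|w|$, so $q\cdot\theta\ge1-\tau$ and $|q-q_0|\le\rho$. Finally, $p(\ell\theta+w)\le\ell+q\cdot w$.
\end{proof}

\subsection{A local estimate}
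Fix a real $f\in C_c^\infty(\R^d)$, a unit vector $e$ and a compact interval $I\subset[1,1+\frac1d]$. Put $u(y,r):=A_rf(y)$ and $U:=\sup_{r\in I}A_rf$. Let $\eps_1\le D^{-C_0}$, where $C_0$ is a large absolute constant, and set
$$\eps_{l+1}:=\eps_l^2,\qquad\delta_l:=\eps_{l+1}^{120},\qquad\sigma_l:=\delta_l^2.$$
Let $\pi_0,\dots,\pi_{N-1}$ be even probability measures, with $\pi_l$ supported in $B(0,\sigma_l/2)$. Define
$$f_N:=f,\qquad f_l:=\pi_l*f_{l+1},\qquad W_l:=\nabla f_l,\qquad\Delta_l:=\pi_l*|W_{l+1}|-|W_l|\ge0,$$
$$\nu_0:=F_e(W_0),\qquad\nu_{l+1}:=\nu_l+F_e(W_{l+1})+\Delta_l.$$
Thus $\nu_l$ measures the failure of $f$ to be monotone around the direction $e$, as seen at resolution $\sigma_l$. Our goal is to show that this failure has little effect on $U$ when $l\ge1$.

\begin{proposition}\label{local}
Let $B$ be a ball of radius $R\ge1$ and $B'$ the concentric ball of radius $R+3\kappa$. Then, with absolute constants that do not depend on $\eps_1$,
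$$\int_B\Psi_e(\nabla U)\lesssim\int_{B'}\nu_0+D^C\log(R+3\kappa)\sum_{m=1}^N\eps_m\int_{B'}\nu_m.$$
\end{proposition}

We first introduce notation attached to a point $x$. A \emph{body} is a pair $P=(y,r)$ with $|y-x|+{\rm dist}(r,I)\le\eps_1$, which we identify with the set $y+rK$. The \emph{depth} of a point $z$ in $P$ is $r-p(z-y)$, and $\Sigma(P,w)$ is the set of points whose depth lies in $[-w,w]$. We write
$$\langle g\rangle_E:=\frac1{|K|}\int_Eg,\qquad P^*:=x+\big(1+\tfrac2d\big)K,\qquad\nu_l^*:=\langle\nu_l\rangle_{P^*}.$$
Every body, together with its $\eps_1$-neighborhood, lies in $P^*$, and all these sets have volume comparable to $|K|$. Put
$$E_m(P):=\sum_{l>m}\langle\nu_l\rangle_{\Sigma(P,4\delta_{l-1})},\qquad\Pi_m:=\sum_{l>m}\eps_l^{10}\nu_l^*.$$
By Fubini's theorem, integrating over all admissible radii,
\begin{equation}\label{average}
\int E_m(y,r)\,dr\lesssim\sum_{l>m}\delta_{l-1}\nu_l^*\le\eps_{m+1}^{110}\Pi_m.
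\end{equation}

\begin{lemma}\label{whitney}
There are finite positive measures $S_0,\dots,S_N$, independent of $x$, such that the following hold for every body $P$.
\begin{enumerate}[label=(\alph*)]
\item There is $G(P)\ge0$ such that $S_m(P)\lesssim G(P)+\nu_m^*$ for all $m$, and
$$-\omega\cdot\nabla u(P)+G(P)\le C\big(\nu_0^*+E_0(P)\big)\qquad\text{whenever }|\omega-3e|\le1.$$
\item If $l\ge m$ and all points of $E$ have depth at least $\sigma_l$ in $P$, then $\langle|W_l|\rangle_E\le S_m(P)+\nu_l^*$. The last term can be omitted if $l=m$.
\item $|\nabla u(P)|+|\partial_ru(P)|\lp S_m(P)+E_m(P)+\Pi_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_0$ be distributed according to Lebesgue measure, and let the steps $Y_{l+1}-Y_l$ be independent with laws $\pi_l$. We write $\E$ for the integral on this $\sigma$-finite space. Each $Y_l$ has Lebesgue distribution, and $|Y_{l'}-Y_l|\le\sigma_l$ for $l'\ge l$. The sequence $\bW_l:=W_l(Y_l)$ is an integrable martingale, and $|\bW_l|$ is a submartingale with conditional increments $\Delta_l(Y_l)$. Given $m$, define
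$$Z_m:=|\bW_m|,\qquad Z_{l+1}:=Z_l\,\frac{|\bW_{l+1}|}{|\bW_l|+\Delta_l(Y_l)}\quad(l\ge m),$$
with $0/0=0$. Then $Z_l$ is a martingale and $0\le Z_l\le|\bW_l|$. So $|\bW_l|-Z_l$ is a nonnegative submartingale that starts at $0$ and has the same conditional increments $\Delta_l(Y_l)$. We set
$$S_m(E):=|K|^{-1}\,\E[\one_E(Y_N)Z_N].$$

Let $\st_m$ be the first $l\in[m,N)$ with $Y_l\notin\Sigma(P,3\delta_l)$, or $N$ if there is none. The event $\mathcal I:=\{Y_N\in P\}$ is determined at time $\st_m$. Moreover,
\begin{equation}\label{defect}
\E\big[|\bW_{\st_m}|-Z_{\st_m}\big]=\sum_{l\ge m}\E[\one_{\{\st_m>l\}}\Delta_l(Y_l)]\le|K|E_m(P).
\end{equation}

(a) By optional stopping, $\nabla u(P)=|P|^{-1}\E[\one_{\mathcal I}\bW_{\st_0}]$. Put $G(P):=\frac12|P|^{-1}\E[\one_{\mathcal I}|\bW_{\st_0}|]$. If $\st_0=l\ge1$, then $Y_l\in\Sigma(P,4\delta_{l-1})$. So Lemma \ref{cones}(i) gives the displayed inequality. Also,
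$$|K|S_m(P)=\E[\one_{\mathcal I}Z_{\max(\st_0,m)}]\le\E[\one_{\mathcal I}|\bW_{\st_0}|]+\sum_{l<m}\int_{P^*}\Delta_l.$$

(b) If $Y_l\in E$, then $Y_N\in P$, so $\E[\one_E(Y_l)Z_l]\le|K|S_m(P)$. Also $Y_m$ is then within $\sigma_m$ of $P$. Hence $\E[\one_E(Y_l)(|\bW_l|-Z_l)]\le\sum_{m\le i<l}\int_{P^*}\Delta_i$.

(c) Each component of $\nabla u(P)$, and also $\partial_ru(P)$, has the form $|P|^{-1}\int_Pk\cdot\nabla f$, where $k$ is a constant unit vector or $k(z)=(z-y)/r$. With $\st=\st_m$,
$$\int_Pk\cdot\nabla f=\E[\one_{\mathcal I}\,k(Y_\st)\cdot\bW_\st]+\sum_{l\ge m}\E\big[\one_{\mathcal I}\one_{\{\st\le l\}}\,(k(Y_{l+1})-k(Y_l))\cdot\bW_{l+1}\big].$$
By \eqref{defect}, the first term is $\lesssim\kappa|K|(S_m(P)+E_m(P))$. By (b), the $l$-th summand is $\lesssim\sigma_l|K|(S_m(P)+\nu_{l+1}^*)$.
\end{proof}

In the next three lemmas we fix $1\le m\le N$ and write
$$S:=S_m,\qquad\eps:=\eps_m,\qquad\rho:=\eps^4,\qquad\tau:=\eps^{12},\qquad H:=\eps^{68}.$$
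``Flat'' will mean $(\tau,\rho)$-flat. Let $\theta_0$ be flat and let $q_0$ be a subgradient of $p$ at $\theta_0$. By \eqref{boundary},
\begin{equation}\label{anchored}
\frac rd\big(\nabla u-q_0\,\partial_ru\big)(y,r)=\int f(y+r\theta)(q(\theta)-q_0)\,d\theta+q_0\,u(y,r).
\end{equation}
The vector $\nabla u-q_0\partial_ru$ gives the derivative of $u$ when the body is moved while its supporting hyperplane with normal $q_0$ stays fixed. We compare the integral in \eqref{anchored} with
$$\Gamma(y,r):=\fint_H^{2H}\!\!\int f_m(y+(r-\eta)\theta)(q(\theta)-q_0)\,d\theta\,d\eta.$$
Call a point $w$ of $P=(y,r)$ \emph{exposed} if its depth $\eta$ lies in $(0,3H]$ and $q(w'-y)\cdot\theta_0<1-\tau$ for some $w'$ with $|w'-w|<5\eta^2$. Let $P^{\rm ex}$ be the set of exposed points.

\begin{lemma}\label{trace}
For every body $P=(y,r)$,
$$\Big|\int f(y+r\theta)(q(\theta)-q_0)\,d\theta-\Gamma(y,r)\Big|\lp\rho S(P)+S(P^{\rm ex})+E_m(P)+\Pi_m.$$
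\end{lemma}

\begin{proof}
Let $\eta_{m-1}$ be uniform in $[H,2H]$, let $\eta_l$ be uniform in $[\delta_l,2\delta_l]$ for $m\le l<N$, and let $\eta_N=0$. With $y_l:=y+(r-\eta_l)\theta$,
$$f(y_N)-f_m(y_{m-1})=\sum_{l=m}^N\big(f_l(y_l)-f_l(y_{l-1})\big)+\sum_{l=m}^{N-1}\big(f_{l+1}(y_l)-f_l(y_l)\big).$$
Multiply by $q(\theta)-q_0$ and average in $\theta$ and in the $\eta_l$. The integral of $|f_{l+1}-f_l|$ over a set is at most $\sigma_l$ times the integral of $|W_{l+1}|$ over its $\sigma_l$-neighborhood. By polar coordinates and Lemma \ref{whitney}(b), the second sum therefore contributes
$$\lesssim\sum_{l\ge m}\frac{\sigma_l}{\delta_l}\big(S(P)+\nu_{l+1}^*\big)\lesssim\rho S(P)+\Pi_m.$$

Let $L_l$ be the set of points whose depth lies between the least value of $\eta_l$ and the greatest value of $\eta_{l-1}$, and put $\phi(w):=|q(w-y)-q_0|$. Integrating along rays, the first sum contributes
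$$\lesssim\frac\kappa{|K|}\sum_{l\ge m}\E\big[\one_{L_l}(Y_l)\,\phi(Y_l)\,|\bW_l|\big].$$
Along each path the event $Y_l\in L_l$ occurs for at most two values of $l$, and it implies $\st_m\ge l$. Split $|\bW_l|=Z_l+(|\bW_l|-Z_l)$. By the submartingale property and \eqref{defect}, the second parts contribute $\lesssim\kappa E_m(P)$.

In the first parts we may replace $Z_l$ by $Z_N$. Suppose $Y_l\in L_l$. Then $Y_N\in P$, and its depth $\eta$ satisfies $\eta\le3H$ and $|Y_N-Y_l|\le4\eta^2$. By flatness, almost surely either $\phi(Y_l)\le\rho$ or $Y_N$ is exposed. So the first parts contribute $\lesssim\kappa(\rho S(P)+S(P^{\rm ex}))$.
\end{proof}

We now show that there is usually little exposed mass. Fix $z\in\R^d$ and $\theta_0\in\partial K$. For $\frac14\le s\le4$ put
$$\gamma_w(s):=p(w-z+s\theta_0)-s,\qquad K_{s,o}:=\{w:\gamma_w(s)\le o\}=z-s\theta_0+(s+o)K.$$
Each $\gamma_w$ is nonincreasing and $2\kappa$-Lipschitz, so the sets $K_{s,o}$ increase with $s$. For $\mu>0$ define
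$$O_\mu(s):=\sup\big\{o\in[-20H,20H]:S(K_{s,o})\le\mu\big\},$$
with the value $-20H$ if the set is empty. This function is also nonincreasing and $2\kappa$-Lipschitz. For $s<s'$ and an interval $J\subset(-20H,20H)$,
\begin{equation}\label{cake}
\int_JS(K_{s',o}\setminus K_{s,o})\,do=\int_0^\infty\big|J\cap[O_\mu(s'),O_\mu(s)]\big|\,d\mu,
\end{equation}
and only $\mu\le\sup_{o\in J}S(K_{s',o})$ contribute. Let $\mathcal M_\mu$ be the uncentered maximal function of $|O_\mu'|$ on $[\frac14,4]$.

Suppose that $x=z-t\theta_0$ with $1-\frac1{2d}\le t\le1+\frac2d$. We say that $(z,x)$ is \emph{$T$-regular} if $\theta_0$ is flat and
$$\Theta:=\int_0^{2T}\mathcal M_\mu(t)\,d\mu\le\eps^{32}T.$$
Since $\|O_\mu'\|_2^2\lesssim\kappa H$, the $L^2$ maximal inequality gives $\int\Theta\,dt\lesssim T\sqrt\kappa\,\eps^{34}$. Together with Lemma \ref{flat} and polar coordinates, this shows that for fixed $z$ and $T$,
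\begin{equation}\label{rare}
\big|\big\{x:1-\tfrac1{2d}\le p(z-x)\le1+\tfrac2d,\ (z,x)\text{ is not $T$-regular}\big\}\big|\lp\eps^2|K|.
\end{equation}

Given a $T$-regular pair, define the \emph{offset} of a body $P=(y,r)$ by $o(P):=r-t+q_0\cdot(y-x)$.

\begin{lemma}\label{sweep}
Let $(z,x)$ be $T$-regular and $0<a\le4\eps^{100}$. Let $P_0$ and $P$ be bodies with centers within distance $a$ of $x$, and put $o_0:=o(P_0)$. Assume that
$$S(P_0)\le T,\qquad|o_0|\le\eps^{100},\qquad o_0-a\le o(P)\le o_0-5\rho a.$$
Then $S(P)\le2T$ and $S(P^{\rm ex})\lp\rho T$.
\end{lemma}

\begin{proof}
Write $P=(y,r)$ and $\ell:=2a/\tau$. By \eqref{linear},
$$K_{t-\ell,\,o_0-\rho a}\subset P_0,\qquad P\subset K_{t+\ell,\,o_0-4\rho a}.$$
Choose $\mu\in(T,2T)$ with $\mathcal M_\mu(t)\le\eps^{32}$. The first inclusion gives $O_\mu(t-\ell)\ge o_0-\rho a$. Therefore $O_\mu(t+\ell)\ge o_0-\rho a-2\ell\eps^{32}\ge o_0-2\rho a$, and so
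\begin{equation}\label{mass}
S(K_{t+\ell,\,o_0-3\rho a})\le2T.
\end{equation}
In particular $S(P)\le2T$.

Let $w\in P$ be exposed, with depth $\eta$, and let $w'$ be as in the definition. Bounding $p(w-x-b\theta_0)$ from below by means of the functional $q(w'-y)\in K^\circ$, we obtain
\begin{equation}\label{rise}
\gamma_w(t-b)\ge\gamma_w(t)+\tau b-10\eta^2-2a\qquad(0<b\le\tfrac14).
\end{equation}
Also $|\gamma_w(t)-(r-t-\eta)|\le a$. Put $\eta_0:=8a/\tau$.

First consider the exposed points with $\eta\le\eta_0$. They satisfy $\gamma_w(t)\ge o_0-2\eta_0$. By \eqref{rise} with $b=4\eta_0/\tau$, they lie in $K_{t+\ell,o}\setminus K_{t-b,o}$ for every $o\in[o_0-4\rho a,o_0-3\rho a]$. By \eqref{cake} and \eqref{mass}, their $S$-measure is at most
$$\frac{(\ell+b)\Theta}{\rho a}\lesssim\frac{\eps^{32}T}{\tau^2\rho}=\rho T.$$

Next let $b=2^i\eta_0\le3H$ with $i\ge0$, and consider the exposed points with $b<\eta\le2b$. By \eqref{rise}, each of them lies in $K_{t,o}\setminus K_{t-b,o}$ for all $o$ in a subinterval of length $\tau b/2$ of
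$$J_b:=[r-t-3b,\ r-t-b/2].$$
For $o\in J_b$ we have $K_{t,o}\subset P$. By \eqref{cake}, the $S$-measure of these points is at most
$$\frac2\tau\int_0^{2T}\mathcal M_\mu(t)\,\one\big\{O_\mu(t)\in J_b-[0,2\kappa b]\big\}\,d\mu.$$
The intervals $J_b-[0,2\kappa b]$ have overlap $\lesssim\log(2\kappa)$. So the sum over $b$ is $\lp\Theta/\tau\le\rho T$.
\end{proof}

\begin{lemma}\label{constant}
Let $(z,x)$ be $T$-regular. There is a vector $\xi$, independent of $a$, $P_0$ and $P$, such that under the assumptions of Lemma \ref{sweep},
$$\big|\nabla u(P)-q_0\,\partial_ru(P)-\xi\big|\lp\rho T+E_m(P)+\Pi_m.$$
\end{lemma}

\begin{proof}
Write $P=(y,r)$ and $u_m(y,r):=A_rf_m(y)$, and take
$$\xi:=\frac dt\big(\Gamma(x,t)+q_0\,u_m(x,t-H)\big).$$
By Lemmas \ref{trace} and \ref{sweep}, the integral in \eqref{anchored} equals $\Gamma(y,r)$ up to an admissible error.

We have $|y-x|+|r-t|\lesssim\eps^{100}$. Differentiate $\Gamma$ and $u_m(\cdot\,,\cdot-H)$ along the segment from $(x,t)$ to $(y,r)$. This involves $W_m$ only at points of depth at least $H/2$ in $P$. So Lemma \ref{whitney}(b) gives
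$$|\Gamma(y,r)-\Gamma(x,t)|+|u_m(y,r-H)-u_m(x,t-H)|\lp\eps^{100}H^{-1}T.$$
By Lemma \ref{whitney}(b) again,
$$|u-u_m|(y,r-H)\lesssim\sum_{l\ge m}\sigma_l(T+\nu_{l+1}^*)\lesssim\rho T+\Pi_m.$$
By Lemma \ref{whitney}(c) and \eqref{average}, $|u(y,r)-u(y,r-H)|\lp HT+\Pi_m$. Finally, Lemma \ref{whitney}(c) shows that replacing $r/d$ by $t/d$ on the left of \eqref{anchored} also produces an admissible error.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
\emph{Step 1: the errors.} Let $1\le m\le N$. We may ignore the indices $m$ for which $\nu_m$ vanishes on $B'$. For $x\in B$ let $T_m(x)$ be the least number of the form $2^iC_1\eps_m^{-3}\fint_{B'}\nu_m$, with $i\ge0$ an integer, that is at least $C_1\eps_m^{-3}\nu_m^*$. Here $C_1$ is a large absolute constant. Since $|B'|\le(R+3\kappa)^d|K|$, the function $T_m$ takes $\lesssim d\log(R+3\kappa)$ values. Also $\int_BT_m\lesssim\eps_m^{-3}\int_{B'}\nu_m$.

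Let $J_m(x):=\langle\nu_m\rangle_E$, where $E$ is the union of the following sets:
\begin{itemize}
\item the shells $\Sigma((x,r_\pm),21\eps_m^{100})$, where $r_\pm$ are the endpoints of $I$;
\item the set of $z$ with $1-\frac1{2d}\le p(z-x)\le1+\frac2d$ for which $(z,x)$ is not $T_m(x)$-regular.
\end{itemize}
By Fubini's theorem and \eqref{rare}, $\int_BJ_m\lp\eps_m^2\log(R+3\kappa)\int_{B'}\nu_m$. So it suffices to prove that, at each point $x\in B$ where $U$ is differentiable,
\begin{equation}\label{pointwise}
\Psi_e(\nabla U(x))\lesssim\nu_0^*+\Pi_0+\sum_{m=1}^N\Big(\eps_m^{-1}J_m+D^C\big(\eps_m^4T_m+\Pi_m\big)\Big).
\end{equation}

Assume that the left side is positive. It then equals $-\omega\cdot\nabla U(x)$ for some $\omega$ with $|\omega-3e|=1$. We say that $\lambda$ is \emph{attained at stage $n$} if there are $h,j,r$ with $[r-j,r]\subset I$ and
\begin{equation}\label{stage}
\fint_0^ju(x-h\omega,r-o)\,do\ge U(x)+\lambda h.
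\end{equation}
Here we require $h=\eps_{n+1}^{100}$ and $j=\eps_{n+1}^{110}$ if $n<N$. If $n=N$, we require $0<h\le\eps_{N+1}^{100}$ and $j=0$, and the average means the value at $o=0$. Every $\lambda<\Psi_e(\nabla U(x))$ is attained at stage $N$. Hence \eqref{pointwise} follows by iterating the next statement.

\medskip
\noindent\emph{Claim. If $\lambda>0$ is attained at stage $n$, then one of the following holds:
\begin{enumerate}
\item $\lambda\lesssim\nu_0^*+\Pi_0$;
\item $\lambda\lesssim\eps_m^{-1}J_m$ for some $1\le m\le n$;
\item for some $1\le m\le n$, the number $\lambda-D^C(\eps_m^4T_m+\Pi_m)$ is nonpositive or is attained at stage $m-1$.
\end{enumerate}}

\medskip
\emph{Step 2: the dominant level.} A bar will denote the average over $o\in[0,j]$ as in \eqref{stage}. Put
$$c_l:=\langle\nu_l\rangle_{\Sigma((x,r),5\delta_{l-1})}\quad(1\le l\le n),\qquad c:=\max\{\nu_0^*,\,c_1/\eps_1,\dots,c_n/\eps_n\}.$$
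If $|y-x|+|r'-r|\lesssim h$, then $\Sigma((y,r'-o),4\delta_{l-1})\subset\Sigma((x,r),5\delta_{l-1})$ for $l\le n$ and $0\le o\le j$. Using \eqref{average} for the levels $l>n$, we get
\begin{equation}\label{near}
\overline{E_i}(y,r')\lesssim\sum_{i<l\le n}c_l+\Pi_n\qquad(0\le i\le n).
\end{equation}
Since $\overline u(x,r)\le U(x)$, integrating Lemma \ref{whitney}(a) along the segment from $x-h\omega$ to $x$ gives
\begin{equation}\label{segment}
\lambda+\fint_0^h\overline G(x-s\omega,r)\,ds\lesssim c+\Pi_n.
\end{equation}
If $c\le\Pi_n$ or $c=\nu_0^*$, then (1) holds. Otherwise $\Pi_n<c=c_m/\eps_m$ for some $1\le m\le n$. We fix this $m$, use the notation of the preceding lemmas, and put
$$T:=T_m(x),\qquad h':=\eps^{100},\qquad\mathcal R:=\rho T+\Pi_m.$$
Note that $c\le\eps^2T$, $h\le\eps^{200}$ and $j\le\rho h$.

If $r$ is within $20h'$ of an endpoint of $I$, or if no $z\in\Sigma((x,r),5\delta_{m-1})$ makes $(z,x)$ $T$-regular, then $c_m\le J_m$ and (2) holds. So assume that $r$ is farther from the endpoints and that such a $z$ exists. This determines $t$, $\theta_0$, $q_0$ and the vector $\xi$ of Lemma \ref{constant}, with $|t-r|\le5\eps^{120}$. All radii used below lie in $I$. Since $\sum_{m<l\le n}c_l\lesssim\eps^2c\le\rho T$, the estimate \eqref{near} becomes
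\begin{equation}\label{near2}
\overline{E_m}(y,r')\lesssim\mathcal R\qquad\text{if }|y-x|+|r'-r|\lesssim h.
\end{equation}

\emph{Step 3: a body of controlled mass.} By \eqref{segment}, there is $s_0\in[(1-\eps^2)h,h]$ such that $y_0:=x-s_0\omega$ satisfies $\overline G(y_0,r)\lesssim c/\eps^2$. By Lemma \ref{whitney}(a) and the choice of $C_1$, we have $\overline S(y_0,r)\le T$. In particular, $P_0:=(y_0,r-j)$ satisfies $S(P_0)\le T$, and clearly $|o(P_0)|\le\eps^{100}$.

By Lemma \ref{whitney}(a), moving the center from $x-h\omega$ to $y_0$ lowers $\overline u$ by at most $C\eps^2hc\lesssim h\mathcal R$. Now decrease the radius to $r_0:=r-j-20\rho h$. By Lemma \ref{whitney}(c) and \eqref{near2}, this changes $\overline u$ by $\lp h\mathcal R$. Thus
\begin{equation}\label{start}
\overline u(y_0,r_0)\ge U(x)+\lambda h-D^Ch\mathcal R.
\end{equation}
We may assume that $\lambda\ge D^C\mathcal R$ with $C$ as large as needed, since otherwise (3) holds.

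\emph{Step 4: moving back to $x$.} Consider the bodies
$$(y_0+s\omega,\ r_0-o-s\,q_0\cdot\omega),\qquad0\le s\le s_0,\quad0\le o\le j.$$
Their offsets do not depend on $s$, and they satisfy the assumptions of Lemma \ref{sweep} with $a=4h$. The derivative of $u$ with respect to $s$ is $\omega\cdot(\nabla u-q_0\partial_ru)$. By Lemma \ref{constant} and \eqref{near2}, its average over $o$ is $\omega\cdot\xi+O(D^C\mathcal R)$. At $s=s_0$ the center is $x$, so $u\le U(x)$ there. Comparing with \eqref{start}, we conclude that
\begin{equation}\label{slope}
-\omega\cdot\xi\ge\lambda-D^C\mathcal R.
\end{equation}

\emph{Step 5: moving forward.} By \eqref{start}, there is $r_1\in[r_0-j,r_0]$ with $u(y_0,r_1)\ge U(x)+\lambda h-D^Ch\mathcal R$. Put $j':=\eps^{110}$ and consider the bodies
$$(y_0-s\omega,\ r_1-20\rho h'-o+s\,q_0\cdot\omega),\qquad0\le s\le h'-s_0,\quad0\le o\le j'.$$
At $s=0$, Lemma \ref{whitney}(c) and \eqref{average} show that $u$ differs from $u(y_0,r_1)$ by $\lp h'\mathcal R$. All these bodies satisfy the assumptions of Lemma \ref{sweep} with $a=4h'$ and the same $P_0$. By \eqref{average}, the average of $E_m$ over $o\in[0,j']$ is $\lesssim\Pi_m$ for each $s$. So Lemma \ref{constant} and \eqref{slope} show that the $o$-average of $u$ grows at rate at least $\lambda-D^C\mathcal R$ in $s$. At $s=h'-s_0$ the center is $x-h'\omega$, and this average is at least $U(x)+(\lambda-D^C\mathcal R)h'$. This is \eqref{stage} at stage $m-1$, and the claim is proved.
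\end{proof}

\subsection{Choosing the directions}
We turn to Theorem \ref{free}, first for real $f\in C_c^\infty(\R^d)$. Let $U_k:=\sup_{r\in I_k}A_rf$. Take $\eps_1=D^{-C_2}$ and $\Lambda:=4\eps_1^{-240}$. Here $C_2\ge C_0$ is an absolute constant so large that, with $C$ as in Proposition \ref{local},
\begin{equation}\label{choice}
D^C\log(3\Lambda^2)\,\eps_m\le4^{-2^m}\qquad(m\ge1).
\end{equation}
We assume that $r_{k+1}\ge\Lambda^4r_k$, and put
$$a_k:=r_k/\Lambda,\qquad b_k:=\Lambda r_k,\qquad s_k:=\Lambda^2r_k.$$
Let $\upsilon_s$ be the uniform probability density on $B(0,s)$. Let $Q_0$ and $\varphi_0$ be the Dirac mass at the origin, and define
$$\varphi_k:=\upsilon_{a_k}*Q_{k-1},\qquad\ell_k:=\upsilon_{b_k}*\upsilon_{s_k},\qquad Q_k:=\ell_k*\varphi_k,\qquad g_k:=\upsilon_{s_k+10b_k}.$$
For $j\le k$ we have $\varphi_k=\varphi_{j,k}*\varphi_j$, where $\varphi_{j,k}$ is an even probability measure supported in $B(0,2a_k)$. Put
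$$V_k:=\varphi_k*\nabla f,\qquad w_k:=g_k*|V_k|,\qquad\Delta_{j,k}:=\varphi_{j,k}*|V_j|-|V_k|\ge0,\qquad\mathcal E_k:=\sum_{j<k}2^{j-k}g_k*\Delta_{j,k}.$$
Since $\int\Delta_{j,k}=\|V_j\|_1-\|V_k\|_1$, telescoping gives
\begin{equation}\label{errors}
\sum_k\|\mathcal E_k\|_1\lesssim\|\nabla f\|_1.
\end{equation}

\begin{lemma}\label{costs}
Let $\Omega_k:=\max_{l\le k}|U_l-f|$. For every unit vector $e$ we have, pointwise,
$$Q_k*\Psi_e(\nabla U_k)\lesssim g_k*F_e(V_k)+\mathcal E_k,\qquad Q_k*|\nabla U_k|+|\nabla Q_k|*\Omega_k\lesssim w_k+\mathcal E_k.$$
\end{lemma}

\begin{proof}
Rescale so that $r_k=1$, fix a point $y$, and write $B_i:=B(y,s_k+ib_k)$. For $0\le i\le10$ these balls have comparable volumes. The kernel $Q_k$ is supported in $B(0,s_k+2b_k)$, and it satisfies $Q_k\le|B_0|^{-1}$ and $|\nabla Q_k|\le db_k^{-1}|B_0|^{-1}$. For $j\le k$, Lemma \ref{cones}(iii) and the support of $\varphi_{j,k}$ give
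\begin{equation}\label{coarsen}
\fint_{B_4}F_e(V_j)\lesssim g_k*\big(F_e(V_k)+\Delta_{j,k}\big)(y),\qquad\fint_{B_4}|V_j|\lesssim\big(w_k+g_k*\Delta_{j,k}\big)(y).
\end{equation}

Let $j_l:=\max\{k+1-2^l,0\}$ and let $N$ be the first index with $j_N=0$. The measure $\pi_l:=\varphi_{j_{l+1},j_l}$ is supported in the ball of radius $2\Lambda^{-2^l}\le\sigma_l/2$. So Proposition \ref{local} applies on $B_2$, with $W_l=V_{j_l}$. Moreover $\varphi_{j_l,k}*\Delta_l\le\Delta_{j_{l+1},k}$. Together with \eqref{coarsen}, this gives
$$\fint_{B_3}\nu_m\lesssim\sum_{l\le m}g_k*\big(F_e(V_k)+\Delta_{j_l,k}\big)(y).$$
The first inequality of the lemma now follows from \eqref{choice}, because $2^{-2^l}\le2^{j_l-k}$. Applying it to $e$ and $-e$ gives the bound for $Q_k*|\nabla U_k|$.

For the remaining term put $f^{(l)}:=\varphi_l*f$ and $r_l^+:=(1+\frac1d)r_l$. On nonnegative functions, $A_r\le3A_{r_l^+}$ for $r\in I_l$. Hence
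$$|U_l-f|\le|f-f^{(l)}|+3A_{r_l^+}|f-f^{(l)}|+3\fint_{r_l^+K}|f^{(l)}(\cdot+z)-f^{(l)}|\,dz.$$
Write $f^{(l)}-f=\sum_{j<l}(f^{(j+1)}-f^{(j)})$ and integrate gradients along segments. We obtain
$$\int_{B_2}\Omega_k\lesssim\sum_{l\le k}\Big(\kappa r_l\int_{B_4}|V_l|+\sum_{j<l}a_{j+1}\int_{B_4}|V_j|\Big)\lesssim\kappa\sum_{j\le k}2^{j-k}\int_{B_4}|V_j|.$$
Since $d\kappa\le b_k$, the proof is completed by \eqref{coarsen}.
\end{proof}

Lemma \ref{costs} is useful when $e$ is close to the local direction of $V_k$. Each change of $e$ will cost about $w_k$, so we change it as seldom as possible.

Let $x_n$ be distributed according to Lebesgue measure, and let the steps $x_{k-1}-x_k$ be independent with laws $\psi_k:=\ell_k*\upsilon_{a_k}$. We again write $\E$ for the integral. Each $x_k$ has Lebesgue distribution, and the conditional expectation of $g(x_0)$ given $x_n,\dots,x_k$ is $Q_k*g(x_k)$. In particular,
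$$v_k:=Q_k*\nabla f(x_k)=\ell_k*V_k(x_k)$$
is a martingale as $k$ decreases. Let $e_n$ be the direction of $v_n$ (a fixed unit vector if $v_n=0$) and let $\chi_n:=1$. For $k=n-1,\dots,1$ set
$$(\chi_k,e_k):=\begin{cases}(1,\ v_k/|v_k|)&\text{if }\Phi_{e_{k+1}}(v_k)>\frac1{128}w_k(x_k),\\(0,\ e_{k+1})&\text{otherwise.}\end{cases}$$

\begin{lemma}\label{directions}
Let $L_k:=g_k*F_{e_k}(V_k)(x_k)$. Then
$$\sum_{k=1}^n\E\big[\chi_kw_k(x_k)+L_k\big]\lesssim\|\nabla f\|_1.$$
\end{lemma}

\begin{proof}
For $k<n$ we have $e_k\cdot v_k-e_{k+1}\cdot v_k=\chi_k\Phi_{e_{k+1}}(v_k)$ and $\E[e_{k+1}\cdot v_k]=\E[e_{k+1}\cdot v_{k+1}]$. Therefore
$$\frac1{128}\sum_{k<n}\E[\chi_kw_k(x_k)]\le\E[e_1\cdot v_1]-\E[e_n\cdot v_n]\le\|\nabla f\|_1.$$
Also $\E[w_n(x_n)]\le\|\nabla f\|_1$. This bounds the first sum. It also bounds $\sum_k\E[\chi_kL_k]$, since $L_k\le3w_k(x_k)$.

We need two facts about the kernels. First, $\ell_k\le2g_k$ and $g_k\le\ell_k+t_k$, where $t_k$ is the restriction of $g_k$ to $\{|z|>s_k-b_k\}$. The mass of $t_k$ is at most $11d/\Lambda$. Since $g_{k+1}*\varphi_{k,k+1}$ is constant on the support of $\psi_{k+1}*t_k$, it follows that
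\begin{equation}\label{tail}
\psi_{k+1}*t_k\le\tfrac18\,g_{k+1}*\varphi_{k,k+1}.
\end{equation}
Second, $\upsilon_{a_{k+1}}\ge\frac12\upsilon_{a_{k+1}-2s_k}*g_k$, so that $\|V_{k+1}\|_1\le\frac12\|g_k*V_k\|_1+\frac12\|V_k\|_1$. Hence the functions $\Delta_k':=w_k-|g_k*V_k|$ satisfy
\begin{equation}\label{spread}
\sum_k\|\Delta_k'\|_1\lesssim\|\nabla f\|_1.
\end{equation}

Now suppose that $\chi_k=0$. Write $e=e_k=e_{k+1}$, and evaluate all functions at $x_k$. We claim that
\begin{equation}\label{recursion}
L_k\le2\,t_k*F_e(V_k)+C\Delta_k'.
\end{equation}
Let $e'$ be the direction of $g_k*V_k$ (take $e'=e$ if it vanishes), so that $g_k*\Phi_{e'}(V_k)=\Delta_k'$. Let $\alpha$ be as in Lemma \ref{cones}. If $\alpha=0$, then $L_k\le4\Delta_k'$. Otherwise $|e-e'|>\frac12$. Since $\Phi_{e'}(v_k)\le\ell_k*\Phi_{e'}(V_k)\le2\Delta_k'$, we get
$$\ell_k*|V_k|\le|v_k|+2\Delta_k'\le16\big(\Phi_e(v_k)+\Phi_{e'}(v_k)\big)+2\Delta_k'\le\tfrac18w_k+34\Delta_k'.$$
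Using both inequalities of Lemma \ref{cones}(ii),
$$\ell_k*F_e(V_k)\le\tfrac14\alpha^2w_k+C\Delta_k'\le\tfrac12L_k+C\Delta_k'.$$
As $g_k\le\ell_k+t_k$, this proves \eqref{recursion}.

Condition on $x_n,\dots,x_{k+1}$ and apply \eqref{tail} and Lemma \ref{cones}(iii) to the right side of \eqref{recursion}. This gives
$$\E[(1-\chi_k)L_k]\le\tfrac12\E[L_{k+1}]+C\|\Delta_{k,k+1}\|_1+C\|\Delta_k'\|_1.$$
Sum over $k<n$, use \eqref{spread}, and absorb the first term on the right.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{free}}

\begin{proof}[Proof of Theorem \ref{free}]
Let $f\in C_c^\infty(\R^d)$ and put $M_{j,k}:=\max_{j\le l\le k}U_l$. These functions are Lipschitz with compact support, and almost everywhere $\nabla M_{j,k}=\nabla U_l$ for each $l$ attaining the maximum.

If $\chi_k=1$, let $j(k)$ be the largest $j<k$ with $\chi_j=1$, or $1$ if there is none. Along each path the intervals $[j(k),k]$ cover $[1,n]$. Since $|v|\le3e\cdot v+\Psi_e(v)$, we have at the point $x_0$
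\begin{equation}\label{split}
|\nabla M_{1,n}|\le\sum_k\chi_k|\nabla M_{j(k),k}|\le3\sum_k\chi_k\,e_k\cdot\nabla M_{j(k),k}+\sum_l\Psi_{e_l}(\nabla U_l)+4\sum_l\chi_l|\nabla U_l|.
\end{equation}
The last sum accounts for the left endpoints $l=j(k)$ at which the direction has changed. Condition the $l$-th terms of the last two sums on $x_n,\dots,x_l$. By Lemma \ref{costs}, Lemma \ref{directions} and \eqref{errors}, these sums have integral $\lesssim\|\nabla f\|_1$.

For the first sum, write $M_{j(k),k}=M_{1,k}-(M_{1,k}-M_{j(k),k})$. Since $|M_{1,k}-f|\le\Omega_k$, conditioning on $x_n,\dots,x_k$ gives
$$\E\big[\chi_k\,e_k\cdot\nabla M_{1,k}(x_0)\big]\le\E\big[\chi_k\big(|v_k|+|\nabla Q_k|*\Omega_k(x_k)\big)\big].$$
The difference $M_{1,k}-M_{j,k}$ vanishes for $j=1$, and in general it lies between $0$ and $2\Omega_j$. For $j\ge2$, the event $\{\chi_k=1,\ j(k)=j\}$ is determined by $x_n,\dots,x_j$. It implies $\chi_j=1$, and for fixed $j$ these events are disjoint. Conditioning on $x_n,\dots,x_j$, we get
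$$\Big|\sum_k\E\big[\chi_k\,e_k\cdot\nabla(M_{1,k}-M_{j(k),k})(x_0)\big]\Big|\le2\sum_j\E\big[\chi_j\,|\nabla Q_j|*\Omega_j(x_j)\big].$$
Since $|v_k|\le2w_k(x_k)$, Lemmas \ref{costs} and \ref{directions} and \eqref{errors} bound both contributions by $C\|\nabla f\|_1$. Integrating \eqref{split}, we obtain $\|\nabla M_{1,n}\|_1\lesssim\|\nabla f\|_1$.

For $f\in BV(\R^d)$, choose $f^i\in C_c^\infty(\R^d)$ with $f^i\to f$ in $L^1$ and $\|\nabla f^i\|_1\to\var(f)$. The corresponding suprema converge in $L^1$, because the radii stay in a compact subset of $(0,\infty)$. The result follows from the lower semicontinuity of the variation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g\in BV(\R^d)$ be real and let $0<a<b<\infty$. Cut $[a,b]$ into consecutive intervals whose endpoints have ratio $1+\frac1d$, the last one possibly being shorter. Sort them by the residue of their index modulo $\lceil Cd\log D\rceil$. Theorem \ref{free} applies to each class, and the variation of a maximum is at most the sum of the variations. Hence
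\begin{equation}\label{band}
\var\Big(\sup_{a\le r\le b}A_rg\Big)\lesssim d\log(2d\kappa)\var(g).
\end{equation}
By the Sobolev embedding and the maximal theorem, $M_Kg\in L^{d/(d-1)}(\R^d)$, where the exponent is $\infty$ if $d=1$. So by monotone convergence and lower semicontinuity we may let $a\to0$, and also $b\to\infty$, in \eqref{band}. Taking $g=|f|$ proves the inequality, since $\var(|f|)\le\var(f)$.

Now let $f\in W^{1,1}(\R^d)$ and $g=|f|$. We show that $|DM_Kf|(E)=0$ for every compact null set $E$. Given $s>0$, write $M_Kf=\max\{M',M''\}$, where $M'$ uses the radii $r\le s/\kappa$ and $M''$ the others. The function $M''$ is Lipschitz, so $|DM_Kf|(E)\le|DM'|(E)$.

Cover $E$ by open balls $B(y_i,s)$ whose centers are $s$-separated points of $E$. Let $\gamma_i$ be the mean of $g$ on $B(y_i,3s)$. Let $\zeta_i$ be a cutoff supported in that ball, equal to $1$ on $B(y_i,2s)$, with $|\nabla\zeta_i|\le2/s$. On $B(y_i,s)$ we have
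$$M'=\gamma_i+\sup_{r\le s/\kappa}A_r\big(\zeta_i(g-\gamma_i)\big).$$
By \eqref{band}, the Poincar\'e inequality and the bounded overlap of the balls $B(y_i,3s)$,
$$|DM'|(E)\le C_{d,\kappa}\int_{\{{\rm dist}(\cdot,E)<3s\}}|\nabla g|.$$
The right side tends to $0$ as $s\to0$.
\end{proof}

\subsection{Concluding remarks}\label{remarks}
Sorting the dyadic radii into $O(\log D)$ classes, Theorem \ref{free} gives
$$\var\Big(\sup_{k\in\mathbb Z}A_{2^k}|f|\Big)\lesssim\log(2d\kappa)\,\var(f).$$
The growth in $d$ here is optimal. In particular, the separation of the radii in Theorem \ref{free} must be at least a fixed positive power of $d$ if the constant is to be absolute. The test function is the one used in \cite{CW} for the full operator.

\begin{example}
Let $K=B$ be the Euclidean unit ball, $f=\one_B$ and $M^{\rm dy}f:=\sup_{k\in\mathbb Z}A_{2^k}f$. Then $\var(M^{\rm dy}f)\gtrsim\log d\cdot\var(f)$ for large $d$.
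\end{example}

\noindent To see this, note that $A_rf/|B|$ is the density of $X+rX'$, where $X$ and $X'$ are independent and uniform in $B$. For $24/\sqrt d\le r\le1$, the mean of $\big||X+rX'|^2-1-r^2\big|$ is at most $4/d+2r/\sqrt d\le r^2/4$. So at least half of the mass of $A_rf$ lies in the shell
$$\big\{1+\tfrac12r^2\le|x|^2\le1+\tfrac32r^2\big\}.$$
For dyadic $r$ these shells are disjoint and contained in $B(0,2)$. Testing against the vector field $x/|x|$ gives
$$\var(M^{\rm dy}f)\ge(d-1)\int\frac{M^{\rm dy}f(x)}{|x|}\,dx\gtrsim d\,|B|\log d=\log d\cdot\var(f).$$
The same argument applies to radii in geometric progression of any ratio $\Lambda\ge2$, and gives the lower bound $c\log d/\log\Lambda$ when $\Lambda\le d^{1/4}$.

For the full range of radii we do not determine the exact order of growth. Among bodies with $\kappa\le d$, the largest constant lies between $c\sqrt d\log d$, by \cite{CW}, and $Cd\log d$, by Theorem \ref{main}. Our method also gives no information on the conjecture that \eqref{endpoint} holds with $C=1$ for centered intervals on the line.

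\end{document}
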